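# Del Pezzo surfaces over large finite fields of odd characteristic are unirational

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is a constant $q_0$ such that every del Pezzo surface over $\mathbb F_q$, with $q>q_0$ odd, is unirational over $\mathbb F_q$. The new case is degree one and Picard rank one. We first show that a del Pezzo surface of degree one over any perfect field of positive characteristic is unirational if its anticanonical pencil has a rational cuspidal member and a geometric nodal member. We then show that over a perfect PAC field of characteristic $\ne2$, any two del Pezzo surfaces of degree one with the same Galois action dominate each other.

## 1. Introduction

A surface $S$ over a field $k$ is *unirational* if there is a dominant rational map $\mathbb P^2\dashrightarrow S$ defined over $k$. It is a long-standing question, going back to the work of Segre and Manin, whether every del Pezzo surface with a rational point is unirational. Over a finite field a rational point always exists.

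### Previous results

Over finite fields, del Pezzo surfaces of degree at least $2$ are well understood. The classification of their Frobenius classes was completed by Loughran and Trepalin [LT]. They are all unirational, by work of Segre, Manin, Kollár and Pieropan in degree at least $3$ [Ma, Ko, Pi], and of Salgado–Testa–Várilly-Alvarado and Festi–van Luijk in degree $2$ [STVA, FvL].

In degree $1$, all $112$ conjugacy classes of $W(E_8)$ occur as Frobenius classes for large $q$ [BFL]; see [Ka] for small $q$. Much less is known about unirationality.

* Kollár and Mella [KM] proved it when the Picard rank is at least $2$ and the characteristic is not $2$.
* The first unirational examples of Picard rank $1$ were found in 2026 by Cheltsov, Loginov, Orlov and Prokhorov [CLOP], over $\mathbb Q$, $\mathbb F_5$ and $\mathbb C(t)$. They also settled the question over $\mathbb R$. Their surfaces come from Jacobians of anticanonical pencils on del Pezzo surfaces of higher degree; see also [UF]. As they point out, this restricts the Galois action. For instance, it excludes a Frobenius with characteristic polynomial $\Phi_{20}$ on $K_S^\perp$.

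Picard rank $1$ is common. By the equidistribution theorem of [BFL], its limiting proportion as $q\to\infty$ is the proportion of elements of $W(E_8)$ with no nonzero fixed vector, which is about $31\%$.

### New results

A field $k$ is *PAC* if every geometrically integral $k$-variety has a $k$-point. The $k$-points of such a variety are then Zariski dense. Infinite algebraic extensions of finite fields are PAC [FJ].

**Theorem A.**

1. *There is a constant $q_0$ such that, for every odd prime power $q>q_0$, every del Pezzo surface over $\mathbb F_q$ is unirational over $\mathbb F_q$.*
2. *Every del Pezzo surface of degree $1$ over a perfect PAC field of characteristic $p\geq 3$ is unirational.*

In particular, for all but finitely many primes $p$, every del Pezzo surface over every finite field of characteristic $p$ is unirational. Theorem A follows from the next two theorems. The first places no condition on the size of the field.

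**Theorem B.** *Let $S$ be a del Pezzo surface of degree $1$ over a perfect field $k$ of characteristic $p>0$. Suppose that $|-K_S|$ has a cuspidal member defined over $k$ and a nodal member defined over $\bar k$. Then $S$ is unirational over $k$.*

For $p\ge5$ this covers every smooth del Pezzo surface
$$y^2=x^3+f(t)x+g(t),\qquad f\neq0,\quad \deg f\le 3,\quad \deg g\le5 .$$
Theorem B also gives a unirational solution of the inverse Galois problem: over an infinite perfect field of odd characteristic, every continuous homomorphism $\operatorname{Gal}(\bar k/k)\to W(E_8)$ comes from a unirational surface (see Lemma 6.1).

**Theorem C.** *Let $k$ be a perfect PAC field of characteristic $\neq2$, possibly $0$. Let $S$ and $S'$ be del Pezzo surfaces of degree $1$ over $k$ whose Galois representations $\operatorname{Gal}(\bar k/k)\to W(E_8)$ are conjugate. Then there is a dominant rational map $S\dashrightarrow S'$ over $k$.*

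The constant $q_0$ comes from a compactness argument, and we give no value for it. Characteristic $2$ and finitely many small fields remain open, apart from the cases covered by Theorem B. We do not claim that our parametrisations are separable.

### Method

A del Pezzo surface of degree $1$ with a chosen anticanonical curve is determined by a homomorphism $\varphi$ from the $E_8$ lattice to the Jacobian of that curve. In §3 we use Halphen pencils to show that composing $\varphi$ with a suitable isogeny produces a surface dominated by the original one. Artin–Schreier isogenies of $\mathbb G_a$ give Theorem B. Chains of $2$-isogenies, changing the anticanonical curve at each step, give Theorem C.

The description by $\varphi$ and the construction of Halphen pencils are classical; see [Do, CD]. The Abel–Jacobi map from a genus one fibration to its Jacobian is used in [DG] and [CLOP]. Continuous families of torsors in characteristic $p$ go back to Artin [Ar], and their inseparable multisections were studied in [BL]. The recent preprint [RM] proves that supersingular K3 surfaces of Artin invariant at most $9$ are unirational, by sweeping them out with Abel–Jacobi images of rational multisections of moving torsors. Section 4 rests on the same principle, applied to torsors with a multiple fibre over a non-closed field. We use no result of [RM].

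## 2. Marked surfaces and periods

Throughout, $k$ is a perfect field. We use the following standard facts about a del Pezzo surface $S$ of degree $1$ [Ma, Do, Sh].

The pencil $|-K_S|$ has one base point $O$. Each geometric member is an integral curve of arithmetic genus one, smooth at $O$. Blowing up $O$ gives a geometrically rational elliptic surface with a section and irreducible geometric fibres. Conversely, every such relatively minimal elliptic surface arises in this way.

Restriction to the generic fibre identifies $K_S^\perp\subset\operatorname{Pic}S_{\bar k}$ with the Mordell–Weil group over $\bar k(t)$. A nodal member gives a simple pole of the $j$-invariant. In characteristic $\ne2$ there are no other poles.

In the standard lattice $\mathbb Z\ell\oplus\bigoplus_{i=1}^8\mathbb Ze_i$ put
$$\kappa=-3\ell+\sum e_i,\qquad \Lambda=\kappa^\perp .$$
Then $\Lambda$ is the negative definite $E_8$ lattice, and its isometry group is $W=W(E_8)$. A *root* is a vector of square $-2$.

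Over $\bar k$, a *marking* of $S$ is an isometry $\Lambda\cong K_S^\perp$. We extend it by $\kappa\mapsto K_S$. It exhibits $S$ as the blow-up of eight ordered points of $\mathbb P^2$, with exceptional classes $e_i$. Marked surfaces have no nontrivial automorphisms.

Fix a continuous homomorphism $\rho:\operatorname{Gal}(\bar k/k)\to W$, and use it to make $\Lambda$ a Galois module. Over $k$ and its perfect extensions, markings and homomorphisms out of $\Lambda$ are required to be Galois equivariant.

Let $E\in|-K_S|$ be smooth or cuspidal. Its smooth locus, with origin $O$, is the group $G=\operatorname{Pic}^0_E$. This group is an elliptic curve or $\mathbb G_a$, and it determines $(E,O)$. If $S$ is marked, restriction of line bundles gives the *period*
$$\varphi:\Lambda\to G(\bar k).$$
Call a homomorphism out of $\Lambda$ *regular* if its kernel contains no root.

**Lemma 2.1.** *The assignment $(S,E)\mapsto(G,\varphi)$ is an equivalence between marked surfaces with a smooth or cuspidal anticanonical curve, and pairs $(G,\varphi)$ in which $G$ is an elliptic curve or $\mathbb G_a$ and $\varphi$ is regular.*

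*Proof.* The assignment is compatible with $W$ and with field automorphisms. By Galois descent we may therefore assume $k=\bar k$.

If $\alpha$ is a root, then $\alpha-K_S$ is the class of a $(-1)$-curve, and this curve meets $E$ at the point $\varphi(\alpha)$. It cannot pass through $O$, since it would then be a component of a member of $|-K_S|$. So periods are regular.

Conversely, let $(G,\varphi)$ be given, and view the values of $\varphi$ as line bundles on $E$. Define smooth points $p_i\in E$ and a line bundle $\mathcal L$ of degree $3$ by
$$\mathcal O_E(p_i)=\mathcal O_E(O)\otimes\varphi(e_i+\kappa),\qquad \mathcal L=\mathcal O_E(3O)\otimes\varphi(\ell+3\kappa). \tag{1}$$
The $p_i$ are distinct because the $e_i-e_j$ are roots. Embed $E$ in $\mathbb P^2$ by $\mathcal L$ and blow up the $p_i$.

The strict transform of $E$ is an integral anticanonical curve of square $1$, with normal bundle $\mathcal O_E(O)$ and period $\varphi$. By the Hodge index theorem and adjunction, an integral curve disjoint from it would be a $(-2)$-curve. Its class would be a root in $\ker\varphi$. Hence the surface is del Pezzo. The two constructions are mutually inverse. ∎

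We write $S(G,\varphi)$ for this marked surface. Both constructions work unchanged in families.

## 3. Isogenies give dominant maps

We use two standard results. Let $f:X\to\mathbb P^1$ be a fibration of a smooth projective surface over a perfect field, with smooth geometrically connected generic fibre $X_\eta$.

**(R)** (Raynaud [Ra, 5.2 and 8.1.4]; see also [BLR, 9.5/4] and [LLR, §3].) Suppose that $h^0(\mathcal O)=1$ on every geometric fibre. Then the total degree zero part $\mathcal P$ of $\operatorname{Pic}_{X/\mathbb P^1}$ is a smooth algebraic space with Lie algebra $R^1f_*\mathcal O_X$. The closure of the generic zero section is étale over $\mathbb P^1$, and its geometric points are the restrictions of vertical divisor classes. The quotient of $\mathcal P$ by this closure is the Néron model of $\operatorname{Jac}X_\eta$.

**(H)** (The height formula; see [Hr] and [LLR, §4].) If two divisors on $X$ are orthogonal to all components of fibres, then the Néron–Tate pairing of their classes in $\operatorname{Jac}X_\eta$ is minus their intersection number.

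**Proposition 3.1.** *Let $G$ be an elliptic curve or $\mathbb G_a$ over $k$. Let $P\in G(k)$ have finite order $m\ge2$, and let $\psi:G\to G'=G/\langle P\rangle$ be the quotient. Let $\varphi:\Lambda\to G(\bar k)$ be such that $\psi\varphi$ is regular. Let $X$ be the blow-up of $S(G,\varphi)$ at $P$, with exceptional curve $R$. Write $E$ for the strict transform of the given anticanonical curve.*

1. *The system $|mE|$ defines a relatively minimal fibration $f:X\to\mathbb P^1$ whose generic fibre is smooth of genus one. All geometric fibres other than $mE$ are integral, and $R$ has degree $m$ over $\mathbb P^1$.*
2. *The Jacobian fibration of $f$ is the anticanonical pencil of $S(G',\psi\varphi)$. The fibre $mE$ corresponds to the given member with group $G'$. Any other fibre of $f$ is smooth if and only if the corresponding member is smooth.*
3. *The map $\mu(x)=[\,mx-R|_{X_\eta}]$ on the generic fibre defines a dominant rational map $S(G,\varphi)\dashrightarrow S(G',\psi\varphi)$ over $k$.*

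*Proof.* All the constructions below are Galois equivariant, so we check the assertions over $\bar k$.

(1) We have $E\sim-K_X$ and $E^2=0$. The normal bundle $\mathcal N=\mathcal O_E(E)=\mathcal O_E(O-P)$ has order $m$. For $m\nmid i$, the bundle $\mathcal N^i$ has no cohomology. The sequences
$$0\to\mathcal O_X((i-1)E)\to\mathcal O_X(iE)\to\mathcal N^i\to0$$
show that $h^0(iE)=1$ for $0\le i<m$, and that $|mE|$ is a pencil without base points. Filtering $\mathcal O_{mE}$ by powers of the ideal of $E$ gives
$$h^0(\mathcal O_{mE})=1,\qquad \operatorname{Pic}^0_{mE}=\operatorname{Pic}^0_E=G .$$
Thus $f$ has connected fibres of arithmetic genus one, and $R\cdot mE=m$.

We have $K_X^\perp=\Lambda\oplus\mathbb ZE$. A component of a reducible fibre would be a $(-2)$-curve disjoint from $E$. Its class would be $\alpha+nE$ with $\alpha$ a root. Restricting to $E$ gives $\varphi(\alpha)=nP$, contrary to the regularity of $\psi\varphi$. The reduction of another multiple fibre would lie in $|iE|$ for some $0<i<m$, which is also impossible. So all other fibres are integral.

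Restriction therefore identifies $\Lambda=K_X^\perp/\mathbb ZE$ with the group of degree zero divisor classes on $X_\eta$. This group is not torsion, so $f$ is not quasi-elliptic and $X_\eta$ is smooth. By Tsen's theorem,
$$\Lambda\cong(\operatorname{Jac}X_\eta)(\bar k(t)). \tag{2}$$

(2) Put $\infty=f(E)$. Let $J$ be the relatively minimal Jacobian surface and $\mathcal J\subset J$ the Néron model. By (R),
$$\mathcal J_t=\operatorname{Pic}^0_{X_t}\quad(t\ne\infty),\qquad \mathcal J_\infty=G/\langle\mathcal N\rangle=G',\qquad \operatorname{Lie}\mathcal J=R^1f_*\mathcal O_X .$$
The first equality gives the assertion about smooth fibres. The line bundle $R^1f_*\mathcal O_X$ has degree $-\chi(\mathcal O_X)=-1$, so $J$ is a rational elliptic surface. Its Mordell–Weil rank is $8$ by (2), so its fibres are irreducible by the Shioda–Tate formula.

Contracting the zero section gives a del Pezzo surface $S'$ of degree $1$, and (2) becomes an isomorphism $\Lambda\cong K_{S'}^\perp$. It is an isometry by (H), applied to both $X$ and $J$. Thus $S'$ is marked.

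An element $v\in\Lambda\subset\operatorname{Pic}X$ defines a section of $\mathcal P$ with value $\varphi(v)$ at $\infty$. The corresponding section of $\mathcal J$ has value $\psi\varphi(v)$ there. So the period of $S'$ on $J_\infty$ is $\psi\varphi$. By Lemma 2.1, $S'=S(G',\psi\varphi)$.

(3) On the geometric generic fibre, $\mu$ is multiplication by $m$ followed by a translation. It is therefore surjective. ∎

## 4. Proof of Theorem B

We shall construct a family of Halphen surfaces with a fixed Jacobian. The next lemma ensures that the rational curves $\mu(R)$ move in that Jacobian.

**Lemma 4.1.** *Let $k\subset\Omega$ be algebraically closed fields of characteristic $p>0$. Put $K=k(t)$ and $K'=\Omega(t)$. Let $A$ be an elliptic curve over $K$ with $dj(A)/dt\neq0$, and let $Y$ be a torsor under $A_{K'}$.*

*Suppose that $Y$ has a smooth proper model $\mathcal Y\to U_\Omega$, where $U\subset\mathbb A^1_k$ is a nonempty open set defined over $k$. Let $R\subset\mathcal Y$ be a smooth irreducible closed curve, finite of degree $p$ over $U_\Omega$. Define $\mu:Y\to A_{K'}$ by $\mu(x)=[\,px-R|_Y]$.*

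*If the closed point $\mu(R|_Y)$ of $A_{K'}$ comes from a closed point of $A$, then the curve $Y$ is the base change of a curve over $K$.*

*Proof.* Put $L=\Omega(R)$ and let $x\in Y(L)$ be the tautological point. The extension $L/K'$ has prime degree $p$, so there are two cases.

*Case 1: $L/K'$ is separable.* The curve $A$ has no point of order $p$ over $K'^{\,\mathrm{sep}}$. Indeed, the dual of the quotient by such a point would be inseparable of degree $p$. Then $j(A)$ would be a $p$-th power in $K'^{\,\mathrm{sep}}$, contrary to $dj/dt\ne0$.

If $x'\neq x$ is a conjugate of $x$, it follows that
$$\mu(x)-\mu(x')=p(x-x')\ne0 .$$
Thus $\mu(x)$ is not defined over $K'$, and so it generates $L$. By hypothesis, $L=L_0\Omega$ for a finite extension $L_0/K$, which must be separable.

Let $L_1/K$ be its Galois closure, with group $\Gamma$. The torsor $Y$ is split by $L_1\Omega$, so its class lies in $H^1(\Gamma,A(L_1\Omega))$. Since $A$ is not isotrivial, the Lang–Néron theorem gives $A(L_1\Omega)=A(L_1)$. Hence the class of $Y$ comes from $H^1(K,A)$.

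*Case 2: $L/K'$ is inseparable.* Then $L=\Omega(u)$ with $u^p=t$. Since $R$ is smooth, it is the preimage of $U_\Omega$ in the $u$-line.

Choose a nonzero invariant vector field $v$ on $A/K$. Then $v^p=\eta v$ with $\eta\in K$. We have $\eta\ne0$, because $A$ has nonconstant $j$-invariant and is therefore ordinary. Shrink $U$, over $k$, so that $A$ has good reduction and $v$ generates its Lie algebra on $U$. Then $v$ trivialises the vertical tangent bundle of $\mathcal Y$.

The vector field $\partial=\partial/\partial u$ on $R$ kills $t$, so it is vertical in $\mathcal Y$. It vanishes nowhere as a tangent vector to $\mathcal Y$, because $R$ is a smooth closed subvariety. Hence it equals $av$ for a unit $a$ on $R$. The zeros and poles of $a$ lie over the complement of $U$, so
$$a=c\,a_0,\qquad c\in\Omega^\times,\quad a_0\in k(u)^\times .$$

Identify $A_L$ with $Y_L$ by $e\mapsto x+e$. This embeds $K'(Y)$ in $L(A)$ with index $p$, sending a function $g$ to $\tilde g(e)=g(x+e)$. Extend $\partial$ to $L(A)=L\otimes_{K'}K'(A)$ through the first factor. The chain rule gives $\partial\tilde g=a\,v\tilde g$. So the derivation
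$$D=\partial-av$$
kills $K'(Y)$ and satisfies $Du=1$. It follows that $\ker D=K'(Y)$ and $D^p=0$.

The derivations $\partial$ and $v$ commute, and $v$ kills $L$. Jacobson's formula therefore gives
$$0=D^p=-(a^p\eta+\partial^{p-1}a)\,v .$$
Consequently
$$c^{p-1}=-\frac{\partial^{p-1}a_0}{a_0^p\,\eta}\in k(u)\cap\Omega=k .$$
Thus $c\in k$, and $D$ is already defined on $k(u)(A)$. Its kernel there is a function field over $K$ whose base change to $K'$ is $K'(Y)$. ∎

*Proof of Theorem B.* Take $\rho$ to be the Galois action on $K_S^\perp$. Using the cuspidal member, write $S=S(\mathbb G_a,\varphi)$.

Let $\mathfrak h$ be the $8$-dimensional vector group over $k$ with $\mathfrak h(\bar k)=\operatorname{Hom}(\Lambda,\bar k)$, where Galois acts on both source and target. Then $\varphi\in\mathfrak h(k)$. Composition with $\wp(x)=x^p-x$ is a finite étale surjective endomorphism of $\mathfrak h$ defined over $k$.

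Let $B$ be the identity component of the algebraic group
$$\{(\varphi',z)\in\mathfrak h\times\mathbb G_a:\ \wp\circ\varphi'=z\varphi\}.$$
The map $z:B\to\mathbb G_a$ is finite, étale and surjective. So $B$ is a smooth connected unipotent group of dimension one. Since $k$ is perfect, $B\cong\mathbb G_a$.

Write $k(B)=k(b)$. Let $k'$ be its perfect closure and $\Omega$ its algebraic closure. Let $(\varphi',z)\in B(k')$ be the generic point. Then $z$ is transcendental over $k$, and $\wp\varphi'=z\varphi$ is regular.

Apply Proposition 3.1 over $k'$ with $G=\mathbb G_a$, $P=1$, $\psi=\wp$ and period $\varphi'$. We obtain a surface $X$, a curve $R\cong\mathbb P^1_{k'}$ of degree $p$ over the base, and a map
$$\mu:X\dashrightarrow S(\mathbb G_a,z\varphi)\cong S_{k'} .$$
The isomorphism is induced by the automorphism of $\mathbb G_a$ given by multiplication by $z$.

The restriction $\mu|_R$ is defined over $k(b^{1/p^n})$ for some $n$. This is a rational function field over $k$. So $\mu|_R$ gives a rational map
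$$\mathbb A^1_k\times\mathbb P^1_k\dashrightarrow S .$$
It remains to prove that this map is dominant.

Suppose it is not. Then the curve $\mu(R)$ is defined over $k$. We apply Lemma 4.1 to $\bar k\subset\Omega$, with $A$ the generic member of $|-K_S|$. The nodal member gives a simple pole of $j$, so $dj/dt\ne0$. By Proposition 3.1(2), the fibration on $X$ is smooth over the open set of smooth members of $|-K_S|$, which is defined over $k$.

The lemma shows that the generic fibre of $X_\Omega$ descends to $\bar k(t)$. By uniqueness of relatively minimal models, $X_\Omega$ and its multiple fibre $pE$ come from a surface $X_0$ over $\bar k$ with multiple fibre $pE_0$.

Since $H^1(X_0,\mathcal O)=0$, we have $\operatorname{Pic}X_\Omega=\operatorname{Pic}X_0$. So the image of the restriction map
$$K_X^\perp\to\operatorname{Pic}^0(E_\Omega)=\Omega$$
lies in $\operatorname{Pic}^0(E_0)$, which is a one-dimensional $\bar k$-subspace of $\Omega$. This image contains $\varphi'(\Lambda)$. It also contains $1$, the restriction of $-E$. Hence $\varphi'(\Lambda)\subset\bar k$. Then $z\varphi=\wp\varphi'$ forces $z\in\bar k$, a contradiction. ∎

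## 5. Proof of Theorem C

In this section $\operatorname{char}k\ne2$ and $\rho$ is fixed.

### 5.1. A correspondence on the moduli space

Over $\bar k$, normalise $p_1,\dots,p_4$ to be the standard projective frame. Marked surfaces then have a fine moduli space, which is a dense open subset of $\overline M=(\mathbb P^2_{\bar k})^4$. Twisting by $\rho$ gives a smooth geometrically irreducible $k$-variety $M$, whose $k$-points are the marked surfaces over $k$.

Let $N$ be the $k$-variety of triples $(S,E,P)$, where $S$ is a marked surface, $E\in|-K_S|$ is smooth, and $P\in E$ has order $2$. Let $\pi:N\to M$ be the projection. By Lemma 2.1, $N$ is also the moduli space of triples $(E,P,\varphi)$ with $\varphi$ regular.

Given such a triple, let $\psi:E\to E/\langle P\rangle$ be the quotient. Let $\hat P$ generate the kernel of the dual isogeny $\hat\psi$. Let $N^\circ\subset N$ be the open set where $\psi\varphi$ is regular, and define
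$$T:N^\circ\to N,\qquad T(E,P,\varphi)=(E/\langle P\rangle,\hat P,\psi\varphi).$$
Put $\tau=\pi T:N^\circ\to M$.

The fibre of $T$ over $(E,P,\varphi)$ consists of the lifts of $\varphi$ along $\hat\psi$, all of which are regular. So $T$ is finite étale of degree $2^8$. Where $T^2$ is defined,
$$T^2(E,P,\varphi)=(E,P,2\varphi). \tag{3}$$

Write $S\Rightarrow S'$ if one can pass from $S$ to $S'$ in finitely many steps $\pi(n)\mapsto\tau(n)$ with $n\in N^\circ(k)$. By Proposition 3.1, $S\Rightarrow S'$ gives a dominant map $S\dashrightarrow S'$ over $k$. We shall prove that if $k$ is PAC, then $S\Rightarrow S'$ for all $S,S'\in M(k)$.

### 5.2. Three lemmas

**Lemma 5.1.** *The maps $\pi$, $\pi|_{N^\circ}$ and $\tau$ are smooth and surjective. Their geometric fibres are irreducible curves.*

*Proof.* The variety $N$ is étale over the $\mathbb P^1$-bundle of anticanonical curves, and $T$ is étale. So all three maps are smooth of relative dimension one.

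Let $S$ be a geometric point of $M$, with equation $y^2=g(x,t)$, where $g$ is a monic cubic in $x$. The branch curve $g=0$ in $\mathbb P(1,1,2)$ is smooth and connected, and $\pi^{-1}(S)$ is a nonempty open subset of it. A root corresponds to a section of infinite order, which has a $2$-torsion value in only finitely many fibres. Hence $N^\circ$ contains all but finitely many points of $\pi^{-1}(S)$.

Let $K$ be the function field of the $t$-line and $A/K$ the generic member. The function field of $\pi^{-1}(S)$ is the cubic field $F=K(e)$, where $g(e,t)=0$. We use two standard facts from $2$-descent [Ca, §§14–15].

* Lifting a nonzero point $s\in A(K)$ along the dual of the isogeny with kernel $\langle(e,0)\rangle$ amounts to adjoining $\sqrt{x(s)-e}$ to $F$.
* The map $s\mapsto x(s)-e$ induces an injective homomorphism $A(K)/2A(K)\to F^\times/F^{\times2}$.

Since $A(K)\cong\mathbb Z^8$, lifting a basis generates an extension of $F$ of degree $2^8$. Thus the étale cover $\tau^{-1}(S)\to\pi^{-1}(S)$ is connected. ∎

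For an elliptic curve $E$ over an algebraically closed extension of $k$, put $\mathcal A_E=\operatorname{Hom}(\Lambda,E)\cong E^8$.

**Lemma 5.2.**

1. *The rational map $\mathcal A_E\dashrightarrow M$, $\varphi\mapsto S(E,\varphi)$, is dominant.*
2. *A closed subset of $\mathcal A_E$ containing a coset of $\mathcal A_E[2^r]$ for every $r$ is all of $\mathcal A_E$.*

*Proof.* (1) By Lemma 2.1, the marked surfaces with a cuspidal member are the image of an open subset of $\mathbb P(\operatorname{Hom}(\Lambda,\mathbb G_a))=\mathbb P^7$. Since $\dim M=8$, all singular members of a general surface are nodal. Singular members exist, because the discriminant has degree $12$. So the $j$-map of a general surface is surjective and takes finite values only at smooth members. One of these members is isomorphic to $E$.

(2) Use a finite map $E\to\mathbb P^1$ in each coordinate. The image of a proper closed subset of $E^8$ lies in a hypersurface of $(\mathbb P^1)^8$. A fixed hypersurface cannot contain a product of eight sets that are all sufficiently large. ∎

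Let $M^+\subset\overline M$ be the set of configurations in which $p_1,\dots,p_8$ are distinct and lie on a smooth cubic.

**Lemma 5.3.** *The set $M^+$ is open, and its complement has codimension at least $2$.*

*Proof.* Eight distinct points on a smooth cubic lie on exactly a pencil of cubics, by Riemann–Roch. Near such a configuration these pencils form a $\mathbb P^1$-bundle, in which the smooth cubics are an open subset. So $M^+$ is open.

Let $\Sigma$ be the variety of singular cubics through $p_1,\dots,p_4$. Let $\Sigma'\subset\Sigma$ be the closed subset of those that contain a line or are singular at one of these four points. Then $\dim\Sigma'\le3$. Indeed, a line through $i$ of the four points and a conic through the others depend on $(2-i)+(1+i)=3$ parameters. The cubics singular at a given one of the four points form a $\mathbb P^3$.

A member of $\Sigma\setminus\Sigma'$ is singular at a point off the six lines joining the four points, by Bézout. For each such point, the cubics in $\Sigma$ singular there form a $\mathbb P^2$. To see that the conditions are independent, join the singular point to any three of the four points. Hence $\Sigma\setminus\Sigma'$ is irreducible of dimension at most $4$, and its members are integral.

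Now consider
$$I=\{(\Gamma,p_5,\dots,p_8):\ \Gamma\in\Sigma,\ p_5,\dots,p_8\in\Gamma\}.$$
The part over $\Sigma\setminus\Sigma'$ is irreducible of dimension at most $8$. The rest has dimension at most $7$. The map $I\to\overline M$ is surjective, because every pencil of cubics has a singular member. So the first part dominates $\overline M$, and the preimage in $I$ of any divisor of $\overline M$ has dimension at most $7$.

A configuration lying on no smooth cubic has a positive-dimensional fibre in $I$. Such configurations therefore cannot fill a divisor. Coincidences among the $p_i$ also occur only in codimension $2$. ∎

### 5.3. Connecting two surfaces

Assume now that $k$ is PAC, and fix $S,S'\in M(k)$. Define spaces $H_i$ of chains starting at $S$, with endpoint maps $a_i:H_i\to M$. Put $H_0=\operatorname{Spec}k$, let $a_0$ be the point $S$, and set
$$H_{i+1}=H_i\times_{a_i,M,\pi}N^\circ,\qquad a_{i+1}=\tau\circ\mathrm{pr}_2 .$$
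By Lemma 5.1, each $H_i$ is smooth and geometrically irreducible. If $h\in H_i(k)$, then $S\Rightarrow a_i(h)$.

In Steps 1–3 we work over $\bar k$.

**Step 1. The map $a_i$ is dominant for large $i$.**

Let $Z_i$ be the closure of its image, and put $Y_i=\pi^{-1}(Z_i)$. Then
$$Y_i\cap N^\circ\ \subset\ \tau^{-1}(Z_{i+1})=T^{-1}(Y_{i+1}). \tag{4}$$
By Lemma 5.1, the two sides are irreducible closed subsets of $N^\circ$, of dimensions $\dim Z_i+1$ and $\dim Z_{i+1}+1$. So $\dim Z_i$ is nondecreasing. Once it has stabilised, say for $i\ge i_0$, the inclusion (4) is an equality.

Fix $i\ge i_0$, and let $n=(E,P,\varphi)$ be a geometric generic point of $Y_i$. For every $r$, the point $T^rn$ is defined and is generic in $Y_{i+r}$. Equality in (4) gives
$$T^{-2r}(T^{2r}n)\subset Y_i .$$
By (3), $Z_i$ therefore contains $S(E,\varphi')$ for all $\varphi'\in\varphi+\mathcal A_E[2^r]$ and all $r$. Lemma 5.2 gives $Z_i=M$.

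**Step 2. The finite parts of the maps $a_i$ stabilise.**

For $i\ge i_0$, let $F_i$ be the separable algebraic closure of $\bar k(M)$ in $\bar k(H_i)$, and put $d_i=[F_i:\bar k(M)]$. The generic fibre of $a_i$ is geometrically irreducible exactly when $d_i=1$. We use pullback notation for base change of étale algebras along dominant maps.

By Lemma 5.1, both $\pi^*F_i$ and $\tau^*F_{i+1}$ are fields, separable over $\bar k(N)$. Geometric irreducibility is preserved by base change, so $\pi^*F_i$ is the separable algebraic closure of $\bar k(N)$ in $\bar k(H_{i+1})$.

The field $\tau^*F_{i+1}$ also embeds in $\bar k(H_{i+1})$ over $\bar k(N)$. Hence it embeds in $\pi^*F_i$, and $d_{i+1}\le d_i$. For all large $i$ the degrees are equal, and then
$$\pi^*F_i\cong T^*\pi^*F_{i+1}. \tag{5}$$

**Step 3. We have $d_i=1$ for large $i$.**

Let $\mathcal E\to Y_1(4)$ be the universal elliptic curve with a point $Q$ of order $4$. Let $\mathcal A=\operatorname{Hom}(\Lambda,\mathcal E)$. This is an abelian scheme over a smooth irreducible curve, with fibres $\mathcal A_E$.

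There is a dominant rational map
$$\nu:\mathcal A\dashrightarrow N,\qquad (E,Q,\varphi)\mapsto(E,2Q,\varphi).$$
By (3), $T^2\nu=\nu\circ[2]$. Put $\theta=\pi\nu$. Applying (5) twice gives, for all large $i$,
$$\theta^*F_i\cong[2]^*\theta^*F_{i+2}.$$

Let $\Delta_i$ be the union of the finitely many prime divisors of $\mathcal A$ at which $\theta^*F_i$ is ramified. Since $[2]:\mathcal A\to\mathcal A$ is finite étale,
$$\Delta_i=[2^r]^{-1}(\Delta_{i+2r})\qquad\text{for all }r .$$
So $\Delta_i\cap\mathcal A_E$ is stable under translation by all $2$-power torsion points. By Lemma 5.2(2), it is empty or all of $\mathcal A_E$. Thus $\Delta_i$ is a union of fibres.

By the formulas (1), an open subset $\mathcal A^+\subset\mathcal A$ parametrises the following data: a configuration in $M^+$, a smooth cubic through it, and a point of order $4$ on that cubic. Here the origin of the cubic is determined by $\mathcal O_E(O)=\mathcal O_E(3)(-\sum p_i)$. On $\mathcal A^+$, the map $\theta$ is the forgetful morphism to $M^+$, which is smooth and surjective.

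Suppose that $F_i$ is ramified at a prime divisor $D\subset\overline M$. By Lemma 5.3, $D$ meets $M^+$. Its preimage in $\mathcal A^+$ is therefore a nonempty divisor. This preimage lies in $\Delta_i$, since smooth base change does not remove ramification. It thus contains a dense open subset of some fibre $\mathcal A_E$. This contradicts Lemma 5.2(1).

So $F_i$ is unramified in codimension one on $\overline M=(\mathbb P^2)^4$. By Zariski–Nagata purity it defines a connected finite étale cover of $\overline M$. As $\overline M$ is simply connected, $d_i=1$.

It follows that there is a dense open subset $U\subset M$, defined over $k$, over which the fibres of $a_i$ are nonempty and geometrically irreducible. Since $k$ is perfect and PAC, the fibre over any point of $U(k)$ has a $k$-point. Therefore
$$S\Rightarrow S''\qquad\text{for every }S''\in U(k). \tag{6}$$

**Step 4. The set $\Xi=\{S''\in M(k):S''\Rightarrow S'\}$ is Zariski dense.**

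Let $Z$ be its closure. It is nonempty, as $S'\in\Xi$. For $S''\in\Xi$, the curve $\tau^{-1}(S'')$ is geometrically integral, so its $k$-points are dense. Their images under $\pi$ lie in $\Xi$. Thus $\tau^{-1}(\Xi)\subset\pi^{-1}(Z)$. Since $\tau$ is open, taking closures gives
$$T^{-1}(\pi^{-1}Z)=\tau^{-1}(Z)\subset\pi^{-1}Z .$$

Choose a geometric point $(E,P,\varphi)$ of $\pi^{-1}Z$. By (3), $Z$ contains $S(E,\varphi')$ whenever $2^r\varphi'=\varphi$ for some $r$. Lemma 5.2 gives $Z=M$.

Finally, choose $S''\in\Xi\cap U(k)$. By (6), $S\Rightarrow S''\Rightarrow S'$. This proves Theorem C. ∎

## 6. Proof of Theorem A

**Lemma 6.1.** *Let $k$ be an infinite perfect field of characteristic $\ne2$. Every continuous $\rho:\operatorname{Gal}(\bar k/k)\to W$ is the Galois action of a del Pezzo surface of degree $1$ that has a cuspidal anticanonical curve over $k$ and a nodal one over $\bar k$.*

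*Proof.* Let $\mathfrak h=\operatorname{Hom}(\Lambda,\mathbb G_a)$, twisted by $\rho$ as in §4. By Hilbert's Theorem 90 it is an affine space over $k$, so $\mathfrak h(k)$ is dense.

Consider the regular $\varphi\in\mathfrak h$ for which $S(\mathbb G_a,\varphi)$ has nonconstant $j$-invariant, or equivalently has a nodal member. They form an open subset. It suffices to show that this subset is nonempty over $\bar k$. By Lemma 2.1, we need only one surface over $\bar k$ with both kinds of singular member.

Take the sextic in $\mathbb P(1,1,2,3)$ with affine equation
$$y^2=x^3+t^2x^2+t^5+t(\alpha+\beta t+\gamma x),$$
where $\alpha,\beta,\gamma\in\bar k$ are general. Over $t\ne0,\infty$, its branch curve is a general hyperplane section of the smooth surface
$$\{(t,\ x,\ (x^3+t^2x^2+t^5)/t)\}\subset\mathbb A^3 .$$
So it is smooth there by Bertini's theorem.

The member at $t=0$ is the cuspidal curve $y^2=x^3$, and the surface is smooth along it because $\alpha\ne0$. The member at $t=\infty$ is the nodal curve $y^2=x^3+x^2$, and the surface is smooth along it because of the term $t^5$. Thus the sextic is a del Pezzo surface of the required kind. ∎

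*Proof of Theorem A(2).* Let $S$ be a del Pezzo surface of degree $1$ over a perfect PAC field of characteristic $p\ge3$. Such a field is infinite. Lemma 6.1 gives a surface $S_0$ with the same Galois action that satisfies the hypotheses of Theorem B. So $S_0$ is unirational, and it dominates $S$ by Theorem C. ∎

*Proof of Theorem A(1).* Degree at least $2$ is known over all finite fields, as recalled in §1. Suppose that, for an infinite set of odd prime powers $q$, there is a non-unirational del Pezzo surface $S_q$ of degree $1$ over $\mathbb F_q$. Write each as a smooth sextic
$$y^2=x^3+a_2x^2+a_4x+a_6 .$$

Let $k$ be a nonprincipal ultraproduct of these fields. It has characteristic $\ne2$, possibly $0$, and it is perfect and PAC [Ax, FJ]. Smoothness is a constructible condition on the coefficients. So the coefficients of the $S_q$ define a del Pezzo surface $S$ of degree $1$ over $k$.

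By Lemma 6.1 and Theorem C, the following exist over $k$:

* a del Pezzo surface $S_0$ of degree $1$, with a rational cuspidal member and a geometric nodal member;
* a dominant rational map $S_0\dashrightarrow S$.

These data are defined over a finitely generated subring $A\subset k$ containing the coefficients of $S$. After inverting one nonzero element of $A$, all the listed properties hold in every fibre over $\operatorname{Spec}A$.

The ring $A$ is finitely presented over $\mathbb Z$. By Łoś's theorem, the inclusion $A\subset k$ therefore gives homomorphisms $A\to\mathbb F_q$ taking $S$ to $S_q$, for all $q$ in some set belonging to the ultrafilter.

For any such $q$, the specialisation of $S_0$ is unirational over $\mathbb F_q$ by Theorem B, and it dominates $S_q$. This contradicts the choice of $S_q$. ∎
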